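\documentclass[12pt,leqno]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\def\al{\alpha}
\def\si{\sigma}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\de{\partial}
\def\Om{\Omega}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\Sym{{\rm Sym}\,}
\def\GL{{\rm GL}\,}
\def\tr{{\rm tr}\,}
\def\trans{\,{}^t\!}
\def\proof{\noindent{\bf Proof.} }
\def\qed{\smallskip\hfill Q.E.D.\medskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{Solvability of systems of real quadratic equations:\\
A dimension-free criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a system of real quadratic equations
$$
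\trans xA_ix=\tr A_i,\qquad i=1,\dots,m,
$$
where the symmetric matrices $A_i$ are orthonormal for the trace inner product. Barvinok and Rudelson proved that it has a real solution if $\|A_1^2+\cdots+A_m^2\|\le 10^{-6}/m,$ and asked whether this estimate is optimal. We show that $\|A_1^2+\cdots+A_m^2\|\le 10^{-5}$ suffices, for any number of equations and unknowns. Up to the value of the constant, this is best possible. Under the same hypothesis the quadrics meet transversally at some real point, and every polynomial vanishing on their real intersection lies in the ideal generated by the equations.

The trace normalization resembles D.~M\"uller's use of trace-free coordinates for a pair of quadrics, and we combine it with Morse theory at all scales of the spectrum. As applications, we solve random systems with linearly many equations, bound the rank of solutions of semidefinite programs, obtain $k$-uniform quantum states at the Gilbert--Varshamov rate in every local dimension, and find minimal immersions of spheres whose codimension is at most linear in the degree.
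\footnote[1]{{\it keywords:} real quadric, non-dissipative system, semidefinite relaxation, Morse theory, real Nullstellensatz}
\end{abstract}

\section{Introduction}\label{intro}

Consider a system of $m$ equations
\begin{equation}\label{sys0}
Q_{A_i}(x)=b_i,\qquad i=1,\dots,m,
\end{equation}
in the unknown $x\in\RR^n,$ where $A_1,\dots,A_m$ are linearly independent elements of the space $\Sym(n,\RR)$ of real symmetric matrices, and $Q_A(x):=\trans xAx.$ Every system of real polynomial equations can be encoded in this form, so a simple characterization of solvability cannot be expected.

There is, however, a convex necessary condition: some matrix $X\ge0$ must satisfy $\tr(A_iX)=b_i$ for all $i.$ If we write $X=T\trans T$ and substitute $x=Ty,$ we obtain a system whose right-hand sides are the traces of its forms, and whose solutions yield solutions of \eqref{sys0}. We shall therefore study systems of the form
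\begin{equation}\label{sys}
Q_A(x)=\tr A\quad\text{for every } A\in W,
\end{equation}
where $W\subset\Sym(n,\RR)$ is a linear subspace of dimension $m\ge1.$ The set of real solutions will be denoted by $Z(W).$ A solution $x$ is called {\it transversal} if $Ax\ne0$ for every $A\in W\setminus\{0\},$ i.e., if the normals of the $m$ quadrics at $x$ are linearly independent. In particular, a transversal solution is non-zero.

\medskip
The case of two homogeneous equations is well understood. By the theorem of Finsler and Calabi \cite{calabi}, two forms in at least three variables have a non-trivial common zero unless some linear combination of them is definite. M\"uller \cite{mueller} went further in his work on local solvability of doubly characteristic operators. He calls $W$ {\it non-dissipative} if it contains no positive semidefinite matrix other than $0,$ and shows that this happens exactly when all elements of $W$ become trace-free in suitable linear coordinates (\cite{mueller}, Lemma 2.1). In such coordinates the homogeneous system is of the form \eqref{sys}. By a comparison of traces which rests on the maximum principle, he proves that a non-dissipative pencil containing a form of rank at least three has a transversal zero (\cite{mueller}, Theorem 2.9). He then turns to the {\it form problem}: must a quadratic form which vanishes on the common real zeros belong to the pencil?

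For three or more forms, vanishing traces do not guarantee a non-trivial zero. A criterion due to Agrachev gives a transversal zero if every non-zero element of $W$ has at least $m$ positive eigenvalues (see \cite{agrachev-sachkov}, Ch.~20). A criterion which applies to \eqref{sys} in general, and which can be checked by linear algebra, was found by Barvinok and Rudelson \cite{BR}.

To state it, endow $\Sym(n,\RR)$ with the inner product $\langle A,B\rangle:=\tr(AB).$ We write $|A|$ for the corresponding norm and $\|A\|$ for the operator norm. Given an orthonormal basis $A_1,\dots,A_m$ of $W,$ put
$$
S_W:=A_1^2+\cdots+A_m^2,\qquad \si(W):=\|S_W\|.
$$
The matrix $S_W$ does not depend on the choice of the basis. Since $\tr S_W=m,$ and since every unit vector of $W$ is part of an orthonormal basis, we have
\begin{equation}\label{basic}
m\le\si(W)\,n,\qquad \|A\|^2\le\si(W)\,|A|^2\quad\text{for all } A\in W.
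\end{equation}

\begin{theorem}[Barvinok--Rudelson]\label{thBR}
Assume that $m\ge3$ and $\si(W)\le10^{-6}/m.$ Then \eqref{sys} has a real solution. If all elements of $W$ are trace-free, it has a non-zero real solution.
\end{theorem}

By \eqref{basic}, this hypothesis forces $m\le10^{-3}\sqrt n,$ and it forces every non-zero element of $W$ to have rank at least $10^6m.$ In \cite{BR}, Section 1.4.3, it is asked whether the estimate in Theorem \ref{thBR} is optimal, and in particular whether a random system may have a number of equations proportional to $n.$ Our main result answers both questions: no dependence on $m$ is needed.

\begin{theorem}\label{main}
Let $W\subset\Sym(n,\RR)$ be a subspace of dimension $m\ge1$ such that
\begin{equation}\label{H}
\si(W)\le10^{-5}.
\end{equation}
Then \eqref{sys} has a transversal real solution, and $Z(W)$ has dimension $n-m.$
\end{theorem}

This is sharp up to the constant. For every $m\ge10$ there is a space with $\si(W)=5/8$ and $Z(W)=\emptyset$ (see Remarks \ref{sharp}).

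In contrast with the criteria of Agrachev and of Barvinok and Rudelson, \eqref{H} does not require the individual forms to be large compared with the number of equations. It admits arbitrarily many forms of bounded rank. Like the hypothesis of the Lov\'asz local lemma, it only limits the total weight with which the constraints bear on any one direction in $\RR^n.$

The same hypothesis settles the form problem, and in all degrees.

\begin{theorem}\label{null}
Assume \eqref{H}, and let $A_1,\dots,A_m$ be a basis of $W.$ Then every real polynomial $g$ which vanishes on $Z(W)$ can be written as
$$
g=\sum_{i=1}^m g_i\,(Q_{A_i}-\tr A_i),
$$
with real polynomials $g_i$ of degree at most $\deg g-2.$
\end{theorem}

In the homogeneous case we obtain the following counterpart of M\"uller's results for an arbitrary number of forms. For $m=2,$ his rank hypotheses are much milder than ours.

\begin{cor}\label{hom}
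Let $W$ be non-dissipative, with basis $A_1,\dots,A_m.$ Assume that $\si(\trans TWT)\le10^{-5}$ for one of the matrices $T\in\GL(n,\RR)$ which make $\trans TWT$ trace-free. Then:
\begin{itemize}
\item[(a)] The forms $Q_{A_i}$ have a transversal common real zero.
\item[(b)] The system \eqref{sys0} has a real solution for every $b\in\RR^m.$
\item[(c)] If $C\in\Sym(n,\RR)$ and $Q_C$ vanishes on all common real zeros of the $Q_{A_i},$ then $C\in W.$
\end{itemize}
\end{cor}

Let us describe the method. We normalize the traces, compare traces in order to force a large real intersection, and then, as in \cite{mueller}, pass from a transversal point to an algebraic identity. M\"uller also compares traces, but his geometric step, which concerns nested ellipsoids, is confined to two forms. We study the set of pairs $(A,x)$ with $Q_A(x)>0,$ a device due to Agrachev \cite{agrachev} (see also \cite{agrachev-lerario}). If we could choose such an $x$ continuously in $A,$ for all $A\ne0$ with $\tr A\ge0,$ a degree argument would solve \eqref{sys}. We construct a homological substitute for such a choice.

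Traces enter this construction twice. First, $\tr A\ge0$ implies that at some dyadic scale a fixed proportion of the spectrum of $A$ is positive. Second, \eqref{H} bounds the trace of the negative part of a certain Hessian at that scale, so that its non-positive directions are outnumbered by the positive eigenvalues of $A.$ Morse theory converts this count into a vanishing theorem, as in the proof of the Lefschetz theorem by Andreotti and Frankel \cite{AF}. The relevant scale may jump as $A$ varies, and the different scales are joined by a Mayer--Vietoris argument.

\medskip
Section \ref{inter} carries out this program and shows that $\dim Z(W)\ge n-m.$ In Section \ref{form} we prove that the non-transversal solutions form a set of smaller dimension, over $\RR$ as well as over $\CC,$ and deduce Theorems \ref{main} and \ref{null} and Corollary \ref{hom}. Section \ref{appl} contains the applications, beginning with random systems.

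\section{On the intersection of many real quadrics}\label{inter}

Throughout this section we assume \eqref{H}, write $\si:=\si(W),$ and fix an orthonormal basis $A_1,\dots,A_m$ of $W.$ For dimensions and stratifications of semi-algebraic sets we refer to \cite{BCR}. The empty set has dimension $-\infty.$ Our aim is

\begin{theorem}\label{large}
The set $Z(W)$ has dimension at least $n-m.$
\end{theorem}

\subsection{Auxiliary results}

The following observation is obtained by discarding the eigenvectors with eigenvalue greater than $\gamma.$

\begin{lemma}\label{markov}
Let $q$ be a positive semidefinite quadratic form of trace at most $\tau$ on a Euclidean space, and let $\gamma>0.$ Then $q(v)\le\gamma|v|^2$ on a subspace of codimension at most $\tau/\gamma.$
\end{lemma}

If $C$ is a closed subset of a smooth manifold $M,$ we write
$$
H_q(M|C):=H_q(M,M\setminus C)
$$
for singular homology with integer coefficients. Recall that it may be computed with smooth simplices.

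\begin{lemma}\label{morse}
Let $f_1,\dots,f_p$ be smooth functions on an open subset $\Om$ of $M,$ and put $C^\delta:=\{z\in\Om: f_l(z)\le\delta\text{ for all } l\}.$ Assume that $C^{\delta_0}$ is compact for some $\delta_0>0.$ Assume also that, for all constants $w_1,\dots,w_p>0,$ the Hessian of $\sum_l w_lf_l$ has at least $d$ positive eigenvalues at each critical point of this function in $C^{\delta_0}.$ Then
$$
H_q(M|C^0)=0\quad\text{for } q<d.
$$
\end{lemma}

\proof We may assume that $C^0\ne\emptyset.$ Let $\zeta$ be a relative $q$-cycle, with $q<d.$ The support of $\de\zeta$ is compact and misses $C^0,$ hence it misses $C^\delta$ for some $0<\delta<\delta_0.$ On the open set $U\subset\Om$ where all $f_l<\delta,$ consider
$$
F:=-\sum_l\log(\delta-f_l).
$$
The $f_l$ are bounded on $C^\delta,$ so the sublevel sets of $F$ are compact. Let $z$ be a critical point of $F,$ and put $w_l:=(\delta-f_l(z))^{-1}.$ Then $z$ is a critical point of $\sum_l w_lf_l,$ and the Hessian of $F$ at $z$ is the Hessian of this function plus $\sum_l w_l^2(df_l)^2.$ It therefore has at least $d$ positive eigenvalues.

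Choose a regular value $c>\max_{C^0}F.$ Then $X:=\{F\le c\}$ is a compact manifold with boundary $\{F=c\},$ and its interior $X^\circ$ contains $C^0.$ After a $C^2$-small perturbation of $F,$ supported in $X^\circ,$ all critical points in $X$ are non-degenerate, and the Hessian at each of them still has at least $d$ positive eigenvalues. Morse theory for $-F$ now shows that, up to homotopy, $X$ is obtained from $\de X$ by attaching cells of dimension at least $d$ (see \cite{milnor}, \S\S3, 6 and 22). By excision,
$$
H_q(M,M\setminus X^\circ)\simeq H_q(X,\de X)=0.
$$
Since $\de\zeta$ is supported in $M\setminus X^\circ\subset M\setminus C^0,$ the class of $\zeta$ in $H_q(M|C^0)$ vanishes.

\qed

\begin{lemma}\label{MV}
Let $C_1,\dots,C_p$ be closed subsets of $M,$ and put $C_I:=\bigcap_{i\in I}C_i.$ Assume that $H_q(M|C_I)=0$ whenever $I\ne\emptyset$ and $q<d+\#I.$ Then $H_q(M|C_1\cup\dots\cup C_p)=0$ for $q\le d.$
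\end{lemma}

\proof We argue by induction on $p,$ for all $d$ at once. The case $p=1$ is trivial. Put $C':=C_1\cup\dots\cup C_{p-1},$ and consider the exact Mayer--Vietoris sequence
$$
H_{q+1}(M|C'\cap C_p)\to H_q(M|C'\cup C_p)\to H_q(M|C')\oplus H_q(M|C_p),
$$
with $q\le d.$ The last term vanishes by induction. The sets $C_i\cap C_p,$ $i<p,$ satisfy the hypothesis with $d+1$ in place of $d,$ so the first term vanishes too.

\qed

\subsection{The spectrum at a single scale}

Fix smooth functions $\vp$ and $\psi$ on $\RR$ such that
\begin{gather}
\vp(a)=a^2\ \text{for } |a|\le1,\qquad 1\le\vp(a)\le3\ \text{for } |a|\ge1,\qquad \vp''\ge-2,\label{phi}\\
0\le\psi\le1,\quad \psi=1\ \text{on } [12,24],\quad \psi=0\ \text{outside } (4,32),\quad |\psi''|\le\tfrac1{15}.\label{psi}
\end{gather}
Both are obtained by smoothing piecewise quadratic $C^1$-functions. For $\psi,$ note that a transition from $0$ to $1$ with $|\psi''|=1/15$ needs an interval of length $2\sqrt{15}<8.$ The functions $\tr\vp(A)$ and
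$$
N(A):=\tr\psi(A)
$$
are smooth on $W.$ The next lemma is the first use of the trace normalization.

\begin{lemma}\label{scale}
If $A\ne0$ and $\tr A\ge0,$ then there is some $j\in\ZZ$ such that
$$
\tr\vp(2^jA)<400\,N(2^jA).
$$
\end{lemma}

\proof Let $a\ne0,$ and let $t$ be the power of two with $|a|\le t<2|a|.$ By \eqref{phi},
$$
\sum_{j\in\ZZ}2^{-j}\vp(2^ja)\le\frac{2a^2}t+3t\le7|a|.
$$
If $a>0,$ then $2^ja\in[12,24]$ for some $j,$ so that $\sum_j2^{-j}\psi(2^ja)\ge a/24.$ Let $a_1,\dots,a_n$ be the eigenvalues of $A.$ Since $\tr A\ge0,$ we obtain
$$
0<\sum_j2^{-j}\,\tr\vp(2^jA)\le7\sum_k|a_k|\le14\sum_{a_k>0}a_k\le336\sum_j2^{-j}N(2^jA).
$$
All these sums converge, and the lemma follows.

\qed

Consider the compact set
$$
\Lambda:=\{A\in W:1\le|A|\le2,\ \tr A\ge0\}.
$$
By Lemma \ref{scale}, it is covered by the open sets
$$
\{A:\tr\vp(2^jA)+\ve|2^jA|^2<400\,N(2^jA)\},\qquad j\in\ZZ,\ \ve>0,
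$$
which grow as $\ve$ decreases. We may thus fix one $\ve>0$ and a finite set $J\subset\ZZ$ such that the sets with this $\ve$ and with $j\in J$ cover $\Lambda.$ Put
$$
D(A):=\tr\vp(A)+\ve|A|^2,\qquad \rho(A):=\frac{D(A)}{400\,N(A)}.
$$
The function $\rho$ is smooth and positive on the open set $\{N>0\},$ and we put $\rho:=\infty$ elsewhere. By construction,
\begin{equation}\label{cover}
\text{for every $A\in\Lambda$ there is some $j\in J$ with $\rho(2^jA)<1.$}
\end{equation}
For $0<c<\infty,$ the set $\{\rho\le c\}$ equals $\{\|A\|\ge4,\ D(A)\le400cN(A)\}.$ It is closed, and it is bounded because $N\le n.$ Hence it is compact. This is the only purpose of the term $\ve|A|^2.$

We show next that $\rho$ is strictly convex, except in a number of directions which is small compared with $N(A).$ We abbreviate $\rho''(A;B):=\frac{d^2}{d\tau^2}\rho(A+\tau B)|_{\tau=0},$ and similarly for other functions.

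\begin{lemma}\label{convex}
Let $A\in W$ satisfy $\rho(A)\le9/8.$ Then:
\begin{itemize}
\item[(a)] $450\,\si N(A)\ge1.$
\item[(b)] There is a subspace of $W$ of codimension at most $31050\,\si N(A)$ on which
$$
\rho''(A;B)\ge\frac{|B|^2}{400\,N(A)}.
$$
\end{itemize}
\end{lemma}

\proof By assumption, $\kappa:=D(A)/N(A)\le450.$

(a) Since $N(A)>0,$ we have $\|A\|\ge1.$ Thus every eigenvalue $a$ of $A$ satisfies $\vp(a)\ge\min\{a^2,1\}\ge a^2/\|A\|^2.$ By \eqref{basic},
\begin{equation}\label{Dbig}
\si D(A)\ge\si|A|^2/\|A\|^2\ge1,
\end{equation}
which implies (a).

(b) Put $\chi:=\vp-\kappa\psi,$ where $\kappa$ is kept fixed. Then $\chi''=2$ on $[-1,1],$ and $\chi''\ge-2-450/15=-32$ everywhere. Let $a_1,\dots,a_n$ be the eigenvalues of $A,$ and let $b_{kl}$ be the entries of $B$ in an orthonormal basis of eigenvectors. The Daleckii--Krein formula (see \cite{bhatia}, Section V.3) gives
$$
\frac{d^2}{d\tau^2}\tr\chi(A+\tau B)\Big|_{\tau=0}
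=\sum_{k,l}b_{kl}^2\int_0^1\chi''\big(sa_k+(1-s)a_l\big)\,ds.
$$
The integral equals $2$ if $|a_k|\le1$ and $|a_l|\le1,$ and it is at least $2-34$ in any case. Let $P$ be the spectral projection of $A$ associated with $\{|a|>1\}.$ The sum of the $b_{kl}^2$ over all $(k,l)$ with $\max\{|a_k|,|a_l|\}>1$ is at most $2\,\tr(PB^2).$ Therefore
\begin{equation}\label{hess}
D''(A;B)-\kappa N''(A;B)\ge2|B|^2-68\,\tr(PB^2).
\end{equation}
The form $B\mapsto\tr(PB^2)$ on $W$ is positive semidefinite, and its trace is
$$
\sum_{i=1}^m\tr(PA_i^2)=\tr(PS_W)\le\si\,\tr P\le\si D(A).
$$
By Lemma \ref{markov}, the right-hand side of \eqref{hess} is at least $|B|^2$ on a subspace of codimension at most $68\,\si D(A).$ Intersect this subspace with the kernel of $dN(A).$ For $B$ in this kernel, the quotient rule reduces to
$$
\rho''(A;B)=\frac{D''(A;B)-\kappa N''(A;B)}{400\,N(A)}.
$$
By \eqref{Dbig}, the intersection has codimension at most $69\,\si D(A)\le31050\,\si N(A).$

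\qed

\subsection{Joining the scales}

Let $M:=W\times S^{n-1},$ where $S^{n-1}$ is the unit sphere of $\RR^n.$ For $j\in\ZZ$ we define the compact set
$$
C_j:=\{(A,x)\in M:\ \rho(2^jA)\le1,\quad 2^jQ_A(x)\le2-\rho(2^jA)\},
$$
and we put $C:=\bigcup_{j\in J}C_j.$ By \eqref{cover},
\begin{equation}\label{pos}
(A,x)\in M\setminus C\ \text{ and }\ A\in\Lambda\quad\implies\quad Q_A(x)>0.
\end{equation}

\begin{proposition}\label{vanish}
$H_m(M|C)=0.$
\end{proposition}

\proof By Lemma \ref{MV}, it suffices to show that
\begin{equation}\label{goal}
H_q(M|C_I)=0\quad\text{for } q<m+\#I,
\end{equation}
for every finite non-empty set $I\subset\ZZ.$ The diffeomorphism $(A,x)\mapsto(2A,x)$ maps $C_j$ onto $C_{j-1},$ so we may assume that $\max I=0.$

If $(A,x)\in C_0,$ then $Q_A(x)\le2.$ If moreover $i<0$ and $\rho(2^iA)\le1,$ then $2^iQ_A(x)\le1\le2-\rho(2^iA).$ In the definition of $C_I,$ we thus need to keep only one of the inequalities involving $x.$ This means that $C_I$ is the set where the functions
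$$
f_*(A,x):=Q_A(x)+\rho(A)-2,\qquad f_i(A,x):=\rho(2^iA)-1\quad(i\in I)
$$
are all non-positive. They are smooth on the open set where $N(2^iA)>0$ for all $i\in I,$ and the set where they are all at most $1/8$ is compact. We shall apply Lemma \ref{morse} with $\delta_0=1/8.$

So, let $(A,x)$ be a point of this compact set which is critical for
$$
f:=w_*f_*+\sum_{i\in I}w_if_i,
$$
where all weights are positive. Write $N_i:=N(2^iA)$ and $\nu:=\sum_{i\in I}N_i.$ Since only $f_*$ depends on $x,$ we have $Ax=sx,$ with $s=Q_A(x)<3.$

\medskip
\noindent{\sl Directions in $W.$} Apply Lemma \ref{convex} (b) to each of the matrices $2^iA,$ $i\in I,$ and intersect the resulting subspaces. We obtain a subspace $W'\subset W,$ with
\begin{equation}\label{dimW}
\dim W'\ge m-31050\,\si\nu,
\end{equation}
such that $f_i''(A;B)\ge0$ and $\rho''(A;B)\ge|B|^2/(400N_0)$ for all $B\in W'$ and $i\in I.$

\medskip
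\noindent{\sl Directions in $\RR^n.$} Let $E$ be the sum of the eigenspaces of $A$ with eigenvalue greater than $4.$ Since $s<3,$ the space $E$ is orthogonal to $x,$ hence tangent to $S^{n-1}$ at $x.$ For any real $a,$ we have $\psi(2^ia)\ne0$ for at most three integers $i.$ Moreover, $\psi(2^ia)\ne0$ with $i\le0$ implies $a>4.$ Consequently, $\dim E\ge\nu/3.$

The form $h(v):=\sum_{l=1}^m(A_lx\cdot v)^2$ has trace $S_Wx\cdot x\le\si$ on $\RR^n,$ and its restriction to $E$ has no larger trace. By Lemma \ref{markov}, there is a subspace $E'\subset E,$ with
\begin{equation}\label{dimE}
\dim E'\ge\nu/3-1600\,\si\nu,
\end{equation}
on which $h(v)\le|v|^2/(1600N_0).$ The Cauchy--Schwarz inequality then gives
$$
|Bx\cdot v|\le|B|\,h(v)^{1/2}\le\frac{|B|\,|v|}{40\sqrt{N_0}}\quad\text{for all } B\in W,\ v\in E'.
$$

\medskip
\noindent{\sl The Hessian.} Let $(B,v)\in W'\times E',$ and consider the curve
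$$
\tau\mapsto\Big(A+\tau B,\ \frac{x+\tau v}{|x+\tau v|}\Big).
$$
Along this curve, the second derivatives of the $f_i$ at $\tau=0$ are non-negative. That of $f_*$ is
\begin{align*}
\rho''(A;B)+4\,Bx\cdot v+2\big(Q_A(v)-s|v|^2\big)
&\ge\frac{|B|^2}{400N_0}-\frac{|B|\,|v|}{10\sqrt{N_0}}+2|v|^2\\
&=\Big(\frac{|B|}{20\sqrt{N_0}}-|v|\Big)^2+|v|^2.
\end{align*}
Thus the Hessian of $f$ is positive definite on $W'\times E'.$

Finally, $\#I\le450\,\si\nu$ by Lemma \ref{convex} (a). Together with \eqref{dimW}, \eqref{dimE} and \eqref{H}, this yields
$$
\dim(W'\times E')-m-\#I\ge\Big(\frac13-33100\,\si\Big)\nu\ge0.
$$
Lemma \ref{morse} now gives \eqref{goal}.

\qed

\noindent{\bf Proof of Theorem \ref{large}.} Fix $x_0\in S^{n-1}.$ Let $\Delta\subset W$ be an affine $m$-simplex whose interior contains the ball $\{|A|\le2\}$ and the projection of $C$ to $W.$ Then $\Delta\times\{x_0\}$ is a cycle relative to $M\setminus C.$ By Proposition \ref{vanish}, there is a smooth singular $m$-chain $\Gamma$ in $M\setminus C$ such that
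$$
\de\Gamma=\de\Delta\times\{x_0\}.
$$
Denote its compact support by $K.$

Define $\Phi:\RR^n\to W$ by
$$
\langle\Phi(y),A\rangle=Q_A(y)-\tr A\quad\text{for all } A\in W,
$$
so that $Z(W)=\Phi^{-1}(0).$ For $R>0,$ put $y(A,x):=R\,Q_A(x)_+\,x,$ where $t_+:=\max\{t,0\}.$ Then
$$
\langle\Phi(y(A,x)),A\rangle=R^2\big(Q_A(x)_+\big)^3-\tr A.
$$
At every point of the compact set $K':=\{(A,x)\in K:1\le|A|\le2\}$ we have $\tr A<0$ or $Q_A(x)>0,$ by \eqref{pos}. The open subsets of $K'$ on which the last expression is positive therefore exhaust $K'$ as $R$ increases. We fix $R$ so large that it is positive on all of $K'.$

Assume now that $\dim Z(W)<n-m.$ The set $\{z-y(A,x):z\in Z(W),\ (A,x)\in K\}$ is then a finite union of locally Lipschitz images of products of a stratum of $Z(W)$ with an $m$-simplex. These products have dimension less than $n,$ so the set has Lebesgue measure zero in $\RR^n.$ If we choose a sufficiently small vector $u$ outside of it, then $G(A,x):=\Phi(y(A,x)+u)$ satisfies
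$$
G\ne0\ \text{ on } K,\qquad \langle G(A,x),A\rangle>0\ \text{ on } K'.
$$
Put $\theta(A):=\min\{1,(|A|-1)_+\},$ and
$$
\Psi(A,x):=(1-\theta(A))\,G(A,x)+\theta(A)\,A.
$$
On $K,$ we have $\Psi=G$ where $|A|\le1,$ we have $\langle\Psi,A\rangle>0$ where $1\le|A|\le2,$ and we have $\Psi=A$ where $|A|\ge2.$ Hence $\Psi$ maps $\Gamma$ to a chain in $W\setminus\{0\}$ with boundary $\de\Delta.$ This is impossible, since $0$ is an interior point of $\Delta.$

\qed

\begin{remarks}\label{sharp}
{\rm
(a) The bound in \eqref{H} cannot be allowed to grow with $m.$ Let $u$ and $v$ range over the real numbers, complex numbers, quaternions or octonions, of real dimension $p=1,2,4,8.$ Consider the $p+1$ quadratic forms on $\RR^{2p}$ given by $|u|^2-|v|^2$ and the components of $2u\bar v.$ Their only common zero is the origin. Their matrices are trace-free and pairwise orthogonal, and each has square $I.$ Their span $W_p$ thus satisfies
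$$
\si(W_p)=\frac{p+1}{2p}.
$$
The case $p=1$ is the example in \cite{mueller}, Remark 2.10. The case $p=8$ shows that the best constant in Theorem \ref{main} is at most $9/16.$

For spaces acting on separate sets of variables, $\si$ of the direct sum is the maximum of the individual values. Sums of copies of $W_1$ and $W_2$ give, for every $m\ge2,$ a trace-free space with $\si\le1$ and no non-trivial zero. The space $W_8+\RR I_{16}$ has dimension $10,$ it has $\si=5/8,$ and its system \eqref{sys} has no solution at all. Adding summands $\RR I_2$ in new variables, we obtain such an example for every $m\ge10.$

\medskip
\noindent(b) We do not know the best constant. Also, our proof does not provide an efficient way of finding a solution, a question raised in \cite{BR}, Section 1.4.1.
}
\end{remarks}

\section{The form problem}\label{form}

\subsection{The non-transversal solutions}

In this subsection we assume only that $\si:=\si(W)<1/4.$ Let $\KK$ be $\RR$ or $\CC,$ and let $W_\KK$ be the $\KK$-linear span of $W.$ We keep the notation $Q_A(x)=\trans xAx$ for $x\in\KK^n.$ All dimensions are taken over $\KK,$ and all sets below are semi-algebraic if $\KK=\RR,$ and constructible if $\KK=\CC.$ For a linear subspace $E\subset\KK^n,$ put
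$$
W_E:=\{A\in W_\KK:Q_A|_E=0\}.
$$

\begin{lemma}\label{restrict}
If $E$ has codimension $c,$ then $\dim W_E\le2\si c.$
\end{lemma}

\proof Endow $\KK^n$ with the standard Hermitian inner product, and $W_\KK$ with the inner product $\tr(B^*A).$ Let $P$ be the orthogonal projection onto $E^\perp,$ and let $e_1,\dots,e_n$ be an orthonormal basis adapted to $\KK^n=E\oplus E^\perp.$ If $B\in W_E,$ then the symmetric matrix $(\trans e_kBe_l)_{k,l}$ has Hilbert--Schmidt norm $|B|,$ and its block corresponding to $E\times E$ vanishes. Hence
$$
|B|^2\le2|BP|^2=2\,\tr(PB^*B).
$$
Every orthonormal basis $B_1,\dots,B_m$ of $W_\KK$ arises from one of $W$ by a unitary transformation, so that $\sum_iB_i^*B_i=S_W.$ Summing the above inequality over an orthonormal basis of $W_E,$ we obtain $\dim W_E\le2\,\tr(PS_W)\le2\si c.$

\qed

\begin{proposition}\label{sing}
Let $\al$ be a linear functional on $W_\KK,$ and put
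\begin{align*}
Z&:=\{x\in\KK^n:Q_A(x)=\al(A)\ \text{for all } A\in W_\KK\},\\
\Sigma&:=\{x\in Z:Ax=0\ \text{for some } A\in W_\KK\setminus\{0\}\}.
\end{align*}
Then $\dim Z\le n-m$ and $\dim\Sigma\le n-m-2.$
\end{proposition}

\proof Put $\beta:=1-4\si>0.$ Let $E\subset\KK^n$ be a subspace of codimension $c,$ and choose a complement $U$ of $W_E$ in $W_\KK.$ For $A\in U\setminus\{0\},$ the radical $E_A$ of $Q_A|_E$ is a proper subspace of $E.$ Put
$$
X:=\{(A,x):A\in U\setminus\{0\},\ x\in Z\cap E_A\},
$$
and let $\Sigma(E)$ be the image of $X$ under $(A,x)\mapsto x.$ We prove by induction on $\dim E$ that
\begin{align}
\dim\Sigma(E)+\dim W_E&\le n-m-\beta(c+1)-1,\label{ind1}\\
\dim(Z\cap E)+\dim W_E&\le n-m-\beta c.\label{ind2}
\end{align}
For $E=\KK^n$ we have $W_E=\{0\}$ and $\Sigma(E)=\Sigma,$ so these inequalities imply the proposition.

If $U=\{0\},$ in particular if $E=\{0\},$ then $\Sigma(E)$ is empty and \eqref{ind1} is trivial. Otherwise, partition $U\setminus\{0\}$ into finitely many manifolds $Y,$ on each of which $\dim E_A$ and $\dim(Z\cap E_A)$ are constant. Let $A(\tau)$ be a smooth curve in $Y$ with $A(0)=A,$ and let $x\in E_A.$ Since $Q_{A(\tau)}|_E$ has constant rank, there is a smooth curve $x(\tau)\in E_{A(\tau)}$ with $x(0)=x.$ Differentiating $Q_{A(\tau)}(x(\tau))=0,$ we find that $Q_{\dot A(0)}(x)=0.$ Thus $T_AY\subset U\cap W_{E_A}.$ Since $W_E\subset W_{E_A},$ this gives
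$$
\dim Y\le\dim W_{E_A}-\dim W_E.
$$
By \eqref{ind2} for $E_A,$ the part of $X$ lying over $Y$ has dimension
$$
\dim Y+\dim(Z\cap E_A)\le n-m-\beta(c+1)-\dim W_E.
$$
The fibres of $X\to\Sigma(E)$ have dimension at least one, because $A$ may be rescaled. This proves \eqref{ind1}.

At a point of $(Z\cap E)\setminus\Sigma(E),$ the restrictions to $E$ of the $m-\dim W_E$ forms in a basis of $U$ have linearly independent differentials. By Lemma \ref{restrict}, we therefore have
$$
\dim\big((Z\cap E)\setminus\Sigma(E)\big)+\dim W_E\le n-c-m+2\dim W_E\le n-m-\beta c.
$$
Together with \eqref{ind1}, this proves \eqref{ind2}.

\qed

\subsection{Proofs of the main results}

\noindent{\bf Proof of Theorem \ref{main}.} Apply Proposition \ref{sing} with $\KK=\RR$ and $\al=\tr\!.$ In combination with Theorem \ref{large}, it shows that $Z(W)$ has dimension $n-m,$ whereas the non-transversal solutions form a set of smaller dimension.

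\qed

\noindent{\bf Proof of Theorem \ref{null}.} Put $Q_i:=Q_{A_i}$ and $p_i:=Q_i-\tr A_i,$ and consider the ideals
$$
{\mathfrak a}_0:=(Q_1,\dots,Q_m),\qquad {\mathfrak a}:=(p_1,\dots,p_m)
$$
in $\CC[x_1,\dots,x_n].$ Apply Proposition \ref{sing} with $\KK=\CC$ and $\al=0.$ It shows that the $Q_i$ form a regular sequence, and that their Jacobian has rank $m$ outside a subset of codimension at least two of their zero set. By Serre's criterion, $\CC[x]/{\mathfrak a}_0$ is a finite product of normal domains (see \cite{eisenbud}, Theorem 18.15). The zero set is a cone, hence connected, so there is only one factor. Thus ${\mathfrak a}_0$ is prime.

We claim that every non-zero $g\in{\mathfrak a}$ has a representation
\begin{equation}\label{rep}
g=\sum_ig_ip_i,\qquad \deg g_i\le\deg g-2.
\end{equation}
Choose a representation for which $e:=\max_i\deg g_i$ is minimal, and let $h_i$ be the homogeneous part of degree $e$ of $g_i.$ If $e>\deg g-2,$ then $\sum_ih_iQ_i=0.$ Since the $Q_i$ form a regular sequence, $h_i=\sum_lc_{il}Q_l$ for some skew-symmetric matrix $(c_{il})$ of forms of degree $e-2.$ Replacing $g_i$ by $g_i-\sum_lc_{il}p_l$ then lowers $e,$ a contradiction. This proves the claim.

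By \eqref{rep}, the leading form of every non-zero element of ${\mathfrak a}$ lies in ${\mathfrak a}_0.$ On the other hand, a polynomial of least degree in a non-zero residue class modulo ${\mathfrak a}$ has its leading form outside ${\mathfrak a}_0.$ Since ${\mathfrak a}_0$ is prime, the same is true of a product of two such polynomials. Hence ${\mathfrak a}$ is prime.

Let now $g$ be a real polynomial vanishing on $Z(W),$ and let $x$ be a transversal real solution. By the implicit function theorem, the complex zero set of ${\mathfrak a}$ is, near $x,$ the graph of a holomorphic map in $n-m$ of the coordinates, and this map is real at real points. Thus $g$ vanishes on a non-empty open piece of this irreducible variety, hence on all of it. By Hilbert's Nullstellensatz, $g\in{\mathfrak a}.$ It remains to take real parts in \eqref{rep}.

\qed

\noindent{\bf Proof of Corollary \ref{hom}.} The assertions are invariant under linear changes of coordinates, so we may take $T=I.$ Then (a) follows from Theorem \ref{main}, and (c) from Theorem \ref{null}. By (a), the range of $x\mapsto(Q_{A_i}(x))_i$ contains a neighborhood of the origin. Since this range is a cone, (b) follows.

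\qed

\section{Applications to random, semidefinite and invariant systems}\label{appl}

We begin with the second question of Barvinok and Rudelson, who obtained the following statement for $m$ of order $\sqrt n.$ Related Gaussian systems with $m$ proportional to $n$ have been studied by Subag \cite{subag} and by Montanari and Subag \cite{MS}, with methods that depend on the randomness. Here it serves only to verify \eqref{H}.

\begin{cor}\label{random}
Let $G_1,\dots,G_m$ be independent standard Gaussian vectors in $\Sym(n,\RR),$ where $1\le m\le5\cdot10^{-7}n.$ With probability tending to one as $n\to\infty,$ the system $Q_{G_i}(x)=\tr G_i,$ $i=1,\dots,m,$ has a transversal real solution. In particular, a uniformly random affine subspace of codimension $m$ through $I_n$ contains a positive semidefinite matrix of rank one, with probability tending to one.
\end{cor}

\proof Let $W$ be the span of the $G_i,$ and let ${\cal G}:=(\langle G_i,G_l\rangle)_{i,l}.$ By the standard estimates for Gaussian matrices (see \cite{DS}, Theorems II.11 and II.13), with probability tending to one we have $\|G_i\|\le2\sqrt n$ for all $i,$ and ${\cal G}\ge(n^2/4)I_m.$ In that case, for every unit vector $v,$
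$$
S_Wv\cdot v=\sum_{i,l}({\cal G}^{-1})_{il}\,G_iv\cdot G_lv\le\frac4{n^2}\sum_i|G_iv|^2\le\frac{16m}n\le10^{-5}.
$$
Thus Theorem \ref{main} applies. If $x$ is a transversal solution, then $x\trans x$ has rank one and lies in $I_n+W^\perp.$

\qed

Without any smallness assumption, $\si(W)$ still controls the rank of solutions of the semidefinite relaxation. The classical bound of Barvinok \cite{barvinok} and Pataki \cite{pataki} gives a solution of rank at most $\sqrt{2m}.$ The following one does not involve $m.$

\begin{cor}\label{rank}
For every non-zero subspace $W\subset\Sym(n,\RR)$ there is a matrix $X\ge0$ of rank at most $\lceil10^5\si(W)\rceil$ such that $\tr(AX)=\tr A$ for all $A\in W.$
\end{cor}

\proof Let $r:=\lceil10^5\si(W)\rceil.$ If $A_1,\dots,A_m$ is an orthonormal basis of $W,$ then the matrices $r^{-1/2}A_i\otimes I_r$ form an orthonormal basis of $W\otimes I_r.$ Thus $\si(W\otimes I_r)=\si(W)/r\le10^{-5}.$ Theorem \ref{main} gives $x_1,\dots,x_r\in\RR^n$ with $\sum_lQ_A(x_l)=r\,\tr A$ for all $A\in W.$ Put $X:=r^{-1}\sum_lx_l\trans x_l.$

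\qed

The linear dependence on $\si(W)$ is optimal. For $W=\Sym(n,\RR)$ we have $\si(W)=(n+1)/2,$ and $X=I_n$ is the only solution.

\medskip
In the presence of symmetry, \eqref{H} becomes a count of equations. We then obtain a theorem of Finsler--Calabi type for linearly many forms.

\begin{cor}\label{inv}
Let $G\subset O(n)$ be a compact group acting irreducibly on $\RR^n,$ and assume that $gWg^{-1}=W$ for all $g\in G.$ Then $\si(W)=m/n.$ If $m\le10^{-5}n,$ the following are equivalent:
\begin{itemize}
\item[(i)] $W$ contains no positive definite matrix.
\item[(ii)] All elements of $W$ are trace-free.
\item[(iii)] The forms $Q_A,$ $A\in W,$ have a transversal common real zero.
\end{itemize}
\end{cor}

\proof A symmetric matrix which commutes with $G$ has invariant eigenspaces, hence is scalar. This applies to $S_W,$ whose trace is $m.$ It also shows that, for $A\in W,$ the average of $gAg^{-1}$ over $G$ equals $(\tr A/n)I_n.$ This average lies in $W,$ so (i) implies (ii). Theorem \ref{main} shows that (ii) implies (iii), and (iii) clearly implies (i).

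\qed

As a first instance, consider ${\cal H}:=\CC^{q_1}\otimes\cdots\otimes\CC^{q_p},$ where all $q_i\ge2.$ A unit vector $x\in{\cal H}$ is called a {\it $k$-uniform state} if the reduced density matrix of $xx^*$ on any $k$ of the factors is a multiple of the identity.

\begin{cor}\label{uniform}
There is a $k$-uniform state in ${\cal H},$ provided that
$$
\sum_{\substack{S\subset\{1,\dots,p\}\\1\le\#S\le k}}\ \prod_{i\in S}(q_i^2-1)\le2\cdot10^{-5}\,q_1\cdots q_p.
$$
In particular, let $q\ge2$ be any integer, and let $0<\delta<1/2$ satisfy
\begin{equation}\label{GV}
\delta\log(q^2-1)-\delta\log\delta-(1-\delta)\log(1-\delta)<\log q.
\end{equation}
Then $(\CC^q)^{\otimes p}$ contains a $\lfloor\delta p\rfloor$-uniform state for all sufficiently large $p.$
\end{cor}

\proof Regard ${\cal H}$ as $\RR^n,$ with $n=2q_1\cdots q_p,$ so that Hermitian operators become real symmetric matrices. Let $W$ be the real span of all tensor products which have trace-free Hermitian factors at between $1$ and $k$ places, and identities elsewhere. Its dimension is the sum in the statement, and its elements are trace-free. It is invariant under $U(q_1)\times\cdots\times U(q_p).$ This group acts irreducibly over $\CC$ and contains multiplication by $\sqrt{-1},$ hence it acts irreducibly over $\RR.$ By Corollary \ref{inv}, there is a unit vector $x$ with $x^*Ax=0$ for all $A\in W,$ and this says precisely that $x$ is $k$-uniform.

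For the second assertion, recall that $\sum_{j\le\delta p}\binom pj(q^2-1)^j\le e^{pL},$ where $L$ is the left-hand side of \eqref{GV}.

\qed

Condition \eqref{GV} is the quantum Gilbert--Varshamov bound. For prime powers $q$ it is known to be attained by stabilizer codes (see \cite{feng-ma}, and \cite{yuan-zhu} for a recent refinement). For other $q,$ one usually forms tensor products of states belonging to the prime power factors of $q$ (compare \cite{FJXY}). If $q\equiv2\pmod4,$ one of the factors is a system of qubits, so that this construction cannot exceed Rains' bound $k\le p/3+O(1)$ \cite{rains}. By contrast, \eqref{GV} allows $\delta=0.35$ for $q=10,$ and it allows $\delta\to1/2$ as $q\to\infty$ through all integers.

Notice also that, for equal local dimensions, the space $W$ above contains matrices with only $q^{p-k}$ positive eigenvalues. Neither Agrachev's criterion nor Theorem \ref{thBR} reaches \eqref{GV}.

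\medskip
Our last application concerns minimal isometric immersions between round spheres. Do Carmo and Wallach \cite{DW} classified these immersions and raised the question of how small the target sphere can be. For immersions of $S^d$ by spherical harmonics of degree $k,$ with $d$ fixed, the standard example has a target of dimension of order $k^{d-1},$ and the Barvinok--Pataki bound gives $O(k^{d/2}).$

\begin{cor}\label{minimal}
For every $d\ge2$ there is a constant $C_d$ with the following property. For every $k\ge1,$ there is a homothetic minimal immersion $f:S^d\to S^{r-1},$ with $r\le C_d\,k,$ whose components are spherical harmonics of degree $k.$
\end{cor}

\proof Let $f_0:S^d\to S^{n-1}$ be the standard immersion, whose components are a multiple of an orthonormal basis of the spherical harmonics of degree $k.$ It is homothetic, it is equivariant for an irreducible orthogonal representation of $SO(d+1)$ on $\RR^n,$ and $n\ge k^{d-1}/(d-1)!$ (see \cite{DW}). Let $W$ be the span of the matrices $v\trans v,$ where
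$$
v=f_0(\xi)\quad\text{or}\quad v=df_0(\xi)L\xi,\qquad \xi\in S^d,\ L\in{\mathfrak{so}}(d+1).
$$
The space $W$ is invariant. The matrices $v\trans v$ are the values of two matrix-valued polynomials which are homogeneous of degree $2k$ in $\xi\in\RR^{d+1}$ and of degree at most two in $L.$ Counting coefficients, we see that $\dim W=O(k^d).$ Thus $\si(W)=O(k),$ by Corollary \ref{inv}.

By Corollary \ref{rank}, there is an $r\times n$ matrix $T,$ with $r\le C_d\,k,$ such that $|Tv|=|v|$ for all the above vectors $v.$ Every tangent vector at $\xi$ is of the form $L\xi,$ so $f:=Tf_0$ is a homothetic immersion into $S^{r-1}.$ Its components are eigenfunctions of the Laplacian with a common eigenvalue, hence $f$ is minimal by Takahashi's theorem \cite{takahashi}.

\qed

\end{document}
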